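# One-sided pressure criteria at the critical endpoint for the MHD and Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove scale-invariant regularity criteria for the three-dimensional MHD equations in terms of the negative part of the pressure or the positive part of the Bernoulli pressure. No smallness, continuity in time or uniform integrability is assumed. The criteria improve the logarithmic criterion of Neustupa and Yang. For the Navier–Stokes equations, we show that $p_-\in L^\infty_tL^{3/2}_x$ implies regularity. The corresponding question was open even for $p\in L^\infty_tL^{3/2}_x$. For the positive part of the Bernoulli pressure we obtain the whole Serrin range, including both endpoints.

## 1. Introduction

Fix $\nu,\xi>0$ and consider, in $\mathbb R^3$,
$$
\begin{aligned}
\partial_tu-\nu\Delta u+u\cdot\nabla u-b\cdot\nabla b+\nabla\Pi&=0,\\
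\partial_tb-\xi\Delta b+u\cdot\nabla b-b\cdot\nabla u&=0,\qquad \operatorname{div}u=\operatorname{div}b=0 .
\end{aligned}\tag{1}
$$
Write $U=(u,b)$. The total pressure, the pressure and the Bernoulli pressure are
$$
\Pi=\mathcal R_i\mathcal R_j(u_iu_j-b_ib_j),\qquad p=\Pi-\tfrac12|b|^2,\qquad \mathcal B=p+\tfrac12|U|^2, \tag{2}
$$
where $\mathcal R_i$ are the Riesz transforms. The Navier–Stokes equations are the case $b=0$.

A *suitable weak solution* is a distributional solution $U\in L^\infty_tL^2\cap L^2_t\dot H^1$ satisfying, in distributions,
$$
\partial_t|U|^2+2\nu|\nabla u|^2+2\xi|\nabla b|^2\le\Delta(\nu|u|^2+\xi|b|^2)-\operatorname{div}J, \tag{3}
$$
where $J=(|U|^2+2\Pi)u-2(u\cdot b)b$. A point is *singular* if $U$ is essentially unbounded in each of its neighbourhoods.

We write $f_\pm=\max(\pm f,0)$ and denote Lorentz spaces by $L^{s,q}$. The critical Morrey space $\mathcal M\supset L^{3,\infty}$ has norm
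$$
\|f\|_{\mathcal M}^2=\sup_{x,r}\frac1r\int_{B_r(x)}|f|^2 .
$$

### Previous results

*One-sided conditions.* Let $g$ be $p_-$ or $\mathcal B_+$. Seregin and Šverák [SS] proved regularity for Navier–Stokes if $g$ has a majorant whose local Newtonian potentials are bounded and left-continuous in time. Kang and Lee [KL] extended this to MHD. Neustupa and Yang [NY] proved regularity for MHD if
$$
g\,[\log(1+g)]^{\alpha}\in L^\infty_tL^{3/2} \tag{4}
$$
for some $\alpha>1$.

*Two-sided conditions for Navier–Stokes.* Berselli and Galdi [BG] proved regularity if $p\in L^\sigma_tL^s$ with $2/\sigma+3/s=2$ and $s>3/2$, or if $\|p\|_{L^\infty_tL^{3/2}}$ is small. For small weak-type norms see [JWW]. Constantin [C] weakened the smallness at $s=3/2$ to smallness of $\int|p|^{3/2}$ over sets of small measure, uniformly in time. Whether $p\in L^\infty_tL^{3/2}$ alone suffices is the case $s=3/2$ of the open problem stated by Barker and Wang [BW]. I know of no earlier solution.

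### New results

**Theorem 1.** *Let $U$ be a suitable weak solution of (1) on $\mathbb R^3\times(0,T)$. Let $0<T_0<T$ and $1\le q<\infty$. Assume that one of the following holds on $(0,T_0)$.*

- **(a)** *$p_-$ or $\mathcal B_+$ belongs to $L^\infty_tL^{3/2,1}$.*
- **(b1)** *$(p-\frac16|b|^2)_-\in L^\infty_tL^{3/2,q}$.*
- **(b2)** *$(\mathcal B+\varepsilon|b|^2)_+\in L^\infty_tL^{3/2,q}$ for some $\varepsilon>0$.*
- **(c1)** *$b\in L^\infty_t\mathcal M$ and $p_-\in L^\infty_tL^{3/2,q}$.*
- **(c2)** *$b\in L^\infty_t\mathcal M$ and $\mathcal B_+\in L^\infty_tL^{3/2,q}$.*
- **(c3)** *$b\in L^\infty_t\mathcal M$ and $\mathcal B_+\in L^\sigma_tL^s$, where $2/\sigma+3/s=2$ and $3/2<s\le\infty$.*

*Then $U$ has no singular points in $\mathbb R^3\times(0,T_0]$.*

**Corollary 2 (MHD).** *Condition (4) with any $\alpha>1/3$ implies (a), and hence regularity.*

*Proof.* At a fixed time let $\mu_j=|\{g>2^j\}|$, so that $\|g\|_{L^{3/2,1}}\simeq\sum_{j\in\mathbb Z}2^j\mu_j^{2/3}$. The weak $(1,1)$ inequality gives $\mu_j\le C2^{-j}\|U\|_2^2$, which controls the terms $j\le0$. Condition (4) bounds $\sum_{j\ge1}(2^jj^\alpha)^{3/2}\mu_j$. Since $\sum j^{-3\alpha}<\infty$, Hölder's inequality controls the terms $j\geq 1$. ∎

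Thus (a) contains the main theorem of [NY]. For Navier–Stokes the logarithm disappears completely.

**Theorem 3 (Navier–Stokes).** *A Leray–Hopf solution with $H^1$ data is smooth on $\mathbb R^3\times(0,T_0]$ if one of the following holds on $(0,T_0)$.*

1. *$p_-$ or $(p+\frac12|u|^2)_+$ belongs to $L^\infty_tL^{3/2,q}$ for some $q<\infty$, for example to $L^\infty_tL^{3/2}$.*
2. *$(p+\frac12|u|^2)_+\in L^\sigma_tL^s$, where $2/\sigma+3/s=2$ and $3/2\le s\le\infty$.*

Unlike the earlier conditions, our endpoint conditions allow concentration of the form $g=(T_0-t)^{-1}G(x/\sqrt{T_0-t})$ with an arbitrarily large profile $G\in C_c^\infty$.

For MHD, I do not prove that $p_-\in L^\infty_tL^{3/2}$ or $\mathcal B_+\in L^\infty_tL^{3/2}$ suffices with no information on $b$. The obstacle is that the quantity in the monotonicity formula below gives $u$ and $b$ different weights.

### Method and credit

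Testing the pressure equation against radial weights goes back to [FR] and [SS], and for MHD to [KL, NY]. We use a form of this identity involving a positive weighted energy. This allows us to combine it with the energy inequality where the weighted energy is maximal, which gives $U\in L^\infty_t\mathcal M$ (Section 4).

We then prove a Liouville theorem for blow-up limits (Section 5). It follows the backward uniqueness strategy of [ESS], adapted to MHD in [MNS]. It also uses dimension reduction in the style of Federer, and a rigidity lemma for fields tangent to spheres.

## 2. Known results used

Let $Q_r(z)=B_r(x)\times(t-r^2,t)$ for $z=(x,t)$, and put
$$\mathcal C(z,r)=r^{-2}\int_{Q_r(z)}\big(|U|^3+|\Pi|^{3/2}\big).$$

**(F1) Strong solutions** (see [ST]). Data in $H^1$ generate a unique maximal strong solution. After the initial time it is smooth in time with values in every $H^l$. It can be continued while it stays bounded. It coincides with every weak solution that has the same data and satisfies the energy inequality.

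**(F2) $\varepsilon$-regularity** ([HX, MNS]; for $b=0$, [ESS]). There is $\varepsilon_0=\varepsilon_0(\nu,\xi)>0$ with the following property. If $U$ is a suitable weak solution in $Q_r(z)$ and $\mathcal C(z,r)\le\varepsilon_0$, then each $\nabla^lU$, $l\ge0$, is continuous on $\overline{Q_{r/2}(z)}$ and bounded there by $C_lr^{-1-l}$.

**(F3) Backward uniqueness and unique continuation** ([ESS, Theorems 5.1 and 4.1]). Let $\kappa>0$. Suppose that $f,\nabla f,\nabla^2f,\partial_tf$ are bounded on $\Omega\times(t_1,t_2]$ and that
$$|\partial_tf-\kappa\Delta f|\le C(|f|+|\nabla f|).$$
Then $f\equiv0$ in each of these cases:

- $\Omega$ is a half-space and $f(\cdot,t_2)=0$;
- $\Omega=\mathbb R^3$ and $f$ vanishes on a fixed half-space for all $t\in(t_1,t_2]$.

## 3. A monotonicity formula and an energy inequality

Dyadic summation gives, for $\beta>1$,
$$
\int_{|x-x_0|>L}|U|^2|x-x_0|^{-\beta}\,dx\le C\|U\|_{\mathcal M}^2L^{1-\beta}. \tag{5}
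$$
For a test function $\varphi$ we have $|\mathcal R_i\mathcal R_j\varphi|\le C_\varphi(1+|x|)^{-3}$. So (2) defines $\Pi$ as a distribution, by duality, for every $U\in\mathcal M$. This distribution is continuous under $L^2_{\rm loc}$ convergence with bounded $\mathcal M$ norms.

To treat the two pressures together, let
$$
(v,h,P)=(u,b,p)\qquad\text{or}\qquad(v,h,P)=(b,u,-\mathcal B),
$$
according to whether the hypothesis concerns $p$ or $\mathcal B$. In both cases (2) gives
$$
\partial_i\partial_jS_{ij}=0,\qquad S=v\otimes v-h\otimes h+(P+\tfrac12|h|^2)I. \tag{6}
$$

Fix $\beta\in(1,3]$. Given a centre $x_0$ and $R>0$, put $y=x-x_0$, $n=y/|y|$, and
$$
w=w_R=\frac1R\Big(1+\frac{|y|^2}{R^2}\Big)^{-\beta/2},\qquad k=\frac{\beta|y|^2}{R^2+|y|^2}\,w,\qquad m=3w-k>0 .
$$
Direct calculation gives $0\le k\le\beta w$ and
$$
R\partial_Rw=k-w,\qquad\nabla(yw)=wI-k\,n\otimes n,\qquad|\nabla w|^2\le3R^{-2}kw. \tag{7}
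$$
For a vector $f$ write $f_n=f\cdot n$ and $f_\tau=f-f_nn$. Define the scale-invariant quantities
$$
E=\int w|U|^2,\qquad \Phi=\int w\big(|v|^2+\tfrac12|h|^2\big),\qquad D=R^2\int w|\nabla U|^2,
$$
$$
\delta=\int k\big(|v_\tau|^2+h_n^2\big)+\int mP_+,\qquad e=\int mP_- .
$$
They depend on $(x_0,R,t)$, and we display only the relevant arguments. We have $\Phi\le E\le2\Phi$ and, by (5),
$$
\mathcal A:=\sup_{x_0,R}E\simeq\|U\|^2_{\mathcal M}.
$$
The functions $R^3k$ and $Rm$ are nondecreasing in $R$. Hence
$$
R^3\delta(R)\ \text{ is nondecreasing in }R. \tag{8}
$$

**Lemma 4.** *Let $U\in\mathcal M$, and suppose $P\ge-G$ with $0\le G\in L^{3/2,\infty}$. Then $P$ is a Radon measure, $\delta$ and $e$ are finite, and*
$$
R\partial_R\Phi=\delta-e. \tag{9}
$$

*Proof.* The distribution $P+G$ is nonnegative, so $P$ is a measure and $|P|\le P+2G$. Let $0\le\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. By (2) and (5), $|\langle P,\chi(y/L)\rangle|\le CL$. Also $\int_{|y|<2L}G\le CL$. Thus $|S|(B_L(x_0))\le CL$.

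Let $\phi_L$ be the radial function with $\nabla\phi_L=yw$ that vanishes on $|y|=L$. Test (6) with $\chi(y/L)\phi_L$. The terms with a derivative on $\chi$ are $O(L^{1-\beta})$. Letting $L\to\infty$ gives $\int S:(wI-k\,n\otimes n)=0$. The integrand equals
$$
(w-k)\big(|v|^2+\tfrac12|h|^2\big)+k\big(|v_\tau|^2+h_n^2\big)+mP,
$$
so (9) follows from (7). ∎

For $G\ge0$, $r>0$ and $\Lambda\ge1$ we have
$$
\int Gw_r\le C\|G\|_{L^{3/2,q}},\qquad
\int_r^{\Lambda r}\!\!\int Gw_\rho\,dx\,\frac{d\rho}\rho\le C(1+\log\Lambda)^{1-1/q}\|G\|_{L^{3/2,q}}. \tag{10}
$$
Both follow from Hölder's inequality in Lorentz spaces. For the first, $\|w_r\|_{L^{3,1}}$ is finite and independent of $r$. For the second,
$$
\int_r^{\Lambda r}w_\rho\frac{d\rho}{\rho}\le C\min\{r^{-1},|y|^{-1},(\Lambda r)^{\beta-1}|y|^{-\beta}\},
$$
and the right side has $L^{3,q'}$ norm at most $C(1+\log\Lambda)^{1/q'}$.

**Lemma 5.** *If $U\in H^1_{\rm loc}$ and $\|U\|_{\mathcal M}^2\le A$, then for concentric balls*
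$$
\int_{B_L}(|U|^4+\Pi^2)\le CA\Big(\int_{B_{3L}}|\nabla U|^2+\frac AL\Big).
$$

*Proof.* We use Hedberg's argument. Let $f$ be the maximal function of $1_{B_{3L}}|\nabla U|$. For a.e. $x\in B_{2L}$ and all $r\le L$, comparison with the mean over $B_r(x)$ gives
$$|U(x)|\le Crf(x)+C\sqrt A/r.$$
Optimising in $r$ gives $|U|^2\le C(\sqrt A f+A/L^2)$. The maximal theorem then bounds $\int_{B_{2L}}|U|^4$ as claimed.

The part of $\Pi$ generated in $B_{2L}$ is controlled by the $L^2$ boundedness of the Riesz transforms. By (5), the remainder is at most $CA/L^2$ on $B_L$. ∎

Summing over $L=2^jR$, $j\ge0$, we obtain
$$
R^2\int w(|U|^4+\Pi^2)\le C\mathcal A(D+\mathcal A). \tag{11}
$$
For a strong solution, multiply (3) by $R^2w$ and integrate. We have $R^2|\Delta w|\le Cw$ and, by (7),
$$|J\cdot\nabla w|\le CR^{-1}(|U|^2+|\Pi|)(|u_n|+|b|)\sqrt{kw}.$$
Cauchy–Schwarz, (11) and Young's inequality give, with $c_0=\min(\nu,\xi)$,
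$$
R^2\partial_tE+c_0D\le C\mathcal A(1+N),\qquad N:=\int k(u_n^2+|b|^2)\le3\mathcal A. \tag{12}
$$

## 4. The Morrey bound

In this section $T_*<\infty$, and $U$ is a solution in $C^1([0,T_*);H^l)$ for every $l$. In particular $P(t)\in L^{3/2}$, so Lemma 4 applies.

**Proposition 6.** *If one of the hypotheses of Theorem 1 holds on $(0,T_*)$, then $\sup_{t<T_*}\mathcal A(t)<\infty$.*

The $L^\infty_t$ bounds in the hypotheses hold at every $t<T_*$, by continuity and Fatou's lemma. Constants may depend on these bounds.

### 4.1. Case (a)

Take $\beta=2$. By (9) and (10) with $q=1$, we have $\Phi(r)\le\Phi(\Lambda r)+C$ for all $\Lambda\geq 1$. Since $\Phi(\Lambda r)\le\|U\|_2^2/(\Lambda r)$, letting $\Lambda\to\infty$ proves the claim.

### 4.2. Cases (b2), (c2) and (c3)

Here $(v,h,P)=(b,u,-\mathcal B)$. In case (b2) we may assume $\varepsilon\le1$, and we take $\beta=1+\varepsilon/2$. In the other two cases we take $\beta=3$.

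*A coercivity estimate.* For every $K>0$ there is $C_K$ such that
$$
D\ge KE-C_K\delta. \tag{13}
$$
To prove this, scale to $R=1$. Let $\gamma=\min(1,\beta-1)$ and $0<\theta<1$. Then $w_\theta\le\theta^\gamma|y|^{-2}$ for $|y|\le1$, and $w_\theta\le C\theta^\gamma w_1$ for $|y|\ge1$. Hardy's inequality on the unit ball gives
$$
E(\theta)\le C\theta^\gamma\big(D(1)+E(1)\big). \tag{14}
$$
By (9) and (8),
$$
\tfrac12E(1)\le\Phi(\theta)+\int_\theta^1\delta(\rho)\frac{d\rho}\rho\le C\theta^\gamma\big(D(1)+E(1)\big)+\theta^{-3}\delta(1).
$$
Choosing $\theta$ small proves (13).

*Maximisers.* The quantity $\mathcal A^{1/2}$ is a norm bounded by $C\|U\|_3$, so $\mathcal A(t)$ is locally Lipschitz. At a fixed time, $E$ tends to zero uniformly in $x_0$ as $R\to\infty$ and, by (14), as $R\to0$. It also tends to zero as $|x_0|\to\infty$, locally uniformly in $R$. So the supremum is attained at some $(x_0,R)$. At every time where $\mathcal A$ is differentiable, $\mathcal A'=\partial_tE(x_0,R,t)$.

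We claim that at a maximiser
$$
\delta+N\le C(1+Y), \tag{15}
$$
where $Y=R^{2/\sigma}\|\mathcal B_+(t)\|_s$ in case (c3) and $Y=0$ otherwise. Note that
$$E=2\Phi-\int w|b|^2,\qquad N\le\delta+3\int w|b|^2.$$

In case (b2), put $G=(\mathcal B+\varepsilon|b|^2)_+$. Then $P\ge P_+-G$ and $P\ge\varepsilon|b|^2-G$. Hence (9) gives
$$
0=R\partial_RE\ge\delta+\int(\varepsilon m+w-k)|b|^2-2\int mG .
$$
Our choice of $\beta$ gives $\varepsilon m+w-k\ge\varepsilon w/2$. Now (15) follows from (10).

In cases (c2) and (c3), $\int w|b|^2\le C$ at all centres and scales. Maximality therefore gives $\Phi(2R)-\Phi(R)\le C$. By (8) and (9),
$$
\delta(R)\le C\int_R^{2R}\delta(\rho)\frac{d\rho}\rho\le C+C\int_R^{2R}e(\rho)\frac{d\rho}\rho .
$$
In case (c2), $e\le C$ by (10). In case (c3), $m=3R^4(R^2+|y|^2)^{-5/2}$ has $L^{s'}$ norm $CR^{2/\sigma}$, also when $s=\infty$. So $e(\rho)\le CY$ for $\rho\le2R$. This proves (15).

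*Conclusion.* By (12), (13) and (15),
$$
R^2\mathcal A'\le-c_0K\mathcal A+C_1\mathcal A(1+Y)+C_K'(1+Y),
$$
with $C_1$ independent of $K$. Fix $K$ by $c_0K=2C_1+1$, and suppose $\mathcal A\ge2C_K'$. If $Y\le1$, then $\mathcal A'\le0$. If $Y>1$, then, since $\sigma\ge1$,
$$
\mathcal A'\le CR^{-2}Y^\sigma\mathcal A=C\|\mathcal B_+(t)\|_s^\sigma\,\mathcal A .
$$
Gronwall's inequality for $\max(\mathcal A,2C_K')$ bounds $\mathcal A$.

### 4.3. Cases (b1) and (c1)

Here $(v,h,P)=(u,b,p)$, and we take $\beta=2$. The next lemma uses no hypothesis on the pressure.

**Lemma 7.** *There are $c_1,A_1>0$, depending only on $\nu,\xi$, with the following property. Suppose that $A\ge A_1$, that $\mathcal A\le A$ on $[t_*-R^2,t_*]\subset[0,T_*)$, and that $E(x_0,R,t_*)\ge A-A^{1/4}$. Then at time $t_*$,*
$$
d(R):=\int k\big(|u_\tau|^2+A^{-1}|b|^2\big)\ge c_1 .
$$

*Proof.* Scale to $x_0=0$ and $R=1$. Let $I=[t_*-A^{-7/4},t_*]$. By (12), $\partial_tE+c_0D\le CA^2$ on $I$. Hence
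$$
\int_ID\,dt\le CA^{1/4},\qquad E\ge A-CA^{1/4}\ \text{ on }I .
$$
Choose $t_1\in I$ with $D(t_1)\le CA^2$.

By the Morrey bound and (5), there is a fixed cutoff $\vartheta\in C_c^\infty(\mathbb R^3\setminus\{0\})$, $0\le\vartheta\le1$, such that $\int(1-\vartheta)w|U|^2\le A/8$. Put $F=(f,\tilde f)=\vartheta wU(t_1)$. Then
$$
\|F\|_2\le CA^{1/2},\qquad\|F\|_{H^1}\le CA,\qquad\int U(t_1)\cdot F\ge\tfrac78A-CA^{1/4}.
$$
Equation (1) has the form $\partial_tU=\operatorname{div}Z$ with $|Z|\le C(|\nabla U|+|U|^2+|\Pi|)$. By (11),
$$
\Big|\int\big(U(t_*)-U(t_1)\big)\cdot F\Big|\le CA\,|I|^{1/2}\Big(A\int_I(D+A)\,dt\Big)^{1/2}\le CA^{3/4}.
$$
So for large $A$,
$$
\int U(t_*)\cdot F\ge A/2. \tag{16}
$$

We now bound this pairing from above, with all fields evaluated at $t_*$. Since $k$ is bounded below on $\operatorname{supp}\vartheta$, we have $|\int b\cdot\tilde f|\le CA\sqrt d$.

For $r>0$ and $n\in\mathbb S^2$ define
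$$\psi(rn)=-\int_r^\infty f(\rho n)\cdot n\,d\rho.$$
Then $\partial_r\psi=f_n$, the function $\psi$ vanishes for large $r$, and $\|\psi(r\,\cdot)\|_{L^2(\mathbb S^2)}\le C\|f\|_2$ for all $r$.

Let $\eta$ be so small that $B_{2\eta}$ misses $\operatorname{supp}\vartheta$. Let $\zeta$ be a radial cutoff that vanishes on $B_\eta$, equals $1$ outside $B_{2\eta}$, and satisfies $|\nabla\zeta|\le C/\eta$. From $\int u\cdot\nabla(\zeta\psi)=0$ we get
$$
\int u\cdot f=\int u_\tau\cdot(f-\zeta\nabla\psi)-\int u_n\psi\,\partial_r\zeta .
$$
The first integrand is supported in an annulus on which $k\ge c_\eta>0$. So the first integral is at most $C_\eta\sqrt d\,\|f\|_{H^1}$ in absolute value. The second is at most
$$C\eta^{-1}(A\eta)^{1/2}\eta^{3/2}\|f\|_2\le C\eta A.$$
With (16), this gives $\frac12\le C_\eta\sqrt d+C\eta$. Fixing $\eta$ small proves the lemma. ∎

In case (b1), identity (9) can be rewritten as
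$$
R\partial_RE=\int k\big(|u_\tau|^2+b_n^2+\tfrac13|b|^2\big)+\int m\big(p-\tfrac16|b|^2\big).
$$
In case (c1), we have $|E-\Phi|\le C$ and $\delta\ge d-C/A$. In both cases (10) therefore gives, for $A\ge\max(3,\log\Lambda)$ and $r\le R\le\Lambda r$,
$$
E(R)-E(r)\ge\int_r^Rd(\rho)\frac{d\rho}\rho-K_\Lambda,\qquad K_\Lambda=C(1+\log\Lambda)^{1-1/q}. \tag{17}
$$
Since $q<\infty$, we can fix $\Lambda$ with $c_1\log\Lambda>K_\Lambda$.

Suppose $\mathcal A$ is unbounded. Then there are times $t_*\to T_*$ with
$$A:=\mathcal A(t_*)=\max_{[0,t_*]}\mathcal A\to\infty.$$
Let $(x_0,r)$ be a maximiser at time $t_*$, which exists as in Section 4.2. Then $r\le\|U(0)\|_2^2/A$. So for large $A$ we have $(\Lambda r)^2\le t_*$ and $K_\Lambda\le A^{1/4}$.

By (17), $E(R)\ge A-A^{1/4}$ for all $R\in[r,\Lambda r]$. Lemma 7 gives $d\ge c_1$ on this interval. Using (17) again,
$$
0\ge E(\Lambda r)-E(r)\ge c_1\log\Lambda-K_\Lambda>0 .
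$$
This contradiction completes the proof of Proposition 6. ∎

## 5. A Liouville theorem

From now on $\beta=2$.

### 5.1. Compactness

Call a distributional solution of (1)–(2) on $\mathbb R^3\times(-T,0)$ *$A$-bounded* if
$$
\|U(t)\|^2_{\mathcal M}\le A\ \text{ for a.e. }t,\qquad\int_{Q_r(z)}|\nabla U|^2\le Ar
$$
for every $Q_r(z)$ in its domain. We allow $T=\infty$.

By Lemma 5, on bounded cylinders up to $t=0$ we have $U\in L^4$, $\Pi\in L^2$ and $\partial_tU\in L^2_tH^{-1}$. Hence $U\in C((-T,0];L^2_{\rm loc})$, and the Morrey bound holds for every $t\le 0$ in the domain. We may also test the equations with $U$ times a cutoff, so (3) holds with equality. In particular (F2) applies.

**Lemma 8.** *Let $U_j$ be $A$-bounded on $(-T_j,0)$ with $T_j\to\infty$. A subsequence converges to an $A$-bounded solution $U$ on $(-\infty,0)$ in the following sense.*

- *On bounded cylinders, $U_j\to U$ in $L^3$, $\Pi_j\to\Pi$ in $L^{3/2}$, and $\nabla U_j\rightharpoonup\nabla U$ in $L^2$.*
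- *If $0\ge t_j\to t$, then $U_j(t_j)\to U(t)$ in $L^2_{\rm loc}$.*

*Proof.* The bounds above are uniform in $j$. The Aubin–Lions lemma and the $L^4$ bound give convergence in $L^3$. For the pressure, split the source at radius $L$. The inner part converges in $L^{3/2}$ by the Calderón–Zygmund theorem, and the outer part is locally $O(A/L^2)$. The limit is therefore an $A$-bounded solution.

Equicontinuity in $H^{-1}_{\rm loc}$ gives $U_j(t_j)\rightharpoonup U(t)$ in $L^2_{\rm loc}$. Write the local energy equality up to time $t_j$, with a cutoff $\varphi\ge0$ that is independent of time near $t$. The dissipation is lower semicontinuous, and the other space-time integrals converge. The limit also satisfies the energy equality, so
$$\limsup_j\int\varphi|U_j(t_j)|^2\le\int\varphi|U(t)|^2.$$
Hence the convergence is strong. ∎

Fix $A$, $M$, an exponent $1<q<\infty$, and one of the two choices of $(v,h,P)$. Let $\mathcal K$ be the set of $A$-bounded solutions on $(-\infty,0)$ such that for every $t\le0$,
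$$
P(t)\ge-G_t\quad\text{for some }G_t\ge0\text{ with }\|G_t\|_{L^{3/2,q}}\le M. \tag{18}
$$
This set is invariant under the rescalings
$$
U^{z,r}(x,t)=rU(x_0+rx,\,t_0+r^2t),\qquad z=(x_0,t_0),\quad t_0\le0 .
$$
Since $L^{3/2,q}$ is reflexive, (18) passes to the limit in Lemma 8. So $\mathcal K$ is sequentially compact.

**Theorem 9.** $\mathcal K=\{0\}$.

### 5.2. Fields tangent to spheres

**Lemma 10.** *Let $h$ be smooth on $\mathbb R^3\setminus\{0\}$ and satisfy there*
$$
|h|\le C/|x|,\qquad x\cdot h=0,\qquad\operatorname{div}h=0,\qquad\tfrac12\Delta|h|^2=\operatorname{div}(h\cdot\nabla h).
$$
*Then $h=0$.*

*Proof.* Write $x=rn$, $s=\log r$, $h=r^{-1}a(s,n)$ and $H=\frac12|a|^2$. Then $a(s,\cdot)$ is a divergence-free tangent field on $\mathbb S^2$, bounded uniformly in $s$. With $\nabla_aa$ the covariant derivative, $h\cdot\nabla h=r^{-3}(\nabla_aa-2Hn)$. Therefore
$$
\begin{aligned}
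r^4\operatorname{div}(h\cdot\nabla h)&=\operatorname{div}_{\mathbb S}\nabla_aa+2H-2H_s,\\
r^4\Delta(r^{-2}H)&=H_{ss}-3H_s+2H+\Delta_{\mathbb S}H,
\end{aligned}
$$
and so
$$
H_{ss}-H_s+\Delta_{\mathbb S}H=\operatorname{div}_{\mathbb S}\nabla_aa. \tag{19}
$$

Let $\Gamma X=\nabla_Xa$. This is a trace-free endomorphism of a two-dimensional space, so $\Gamma^2=\frac12(\operatorname{tr}\Gamma^2)I$. Consequently
$$
\nabla_{\mathbb S}H\cdot\nabla_aa=a\cdot\Gamma^2a=H\operatorname{tr}\Gamma^2 .
$$
The Ricci identity on the unit sphere gives $\operatorname{div}_{\mathbb S}\nabla_aa=\operatorname{tr}\Gamma^2+2H$. Put
$$\mu(s)=\int_{\mathbb S^2}H^2,\qquad \mathcal I=\int_{\mathbb S^2}H\operatorname{div}_{\mathbb S}\nabla_aa.$$
Integration by parts gives $\mathcal I=-\int H\operatorname{tr}\Gamma^2$, while the Ricci identity gives $\mathcal I=\int H\operatorname{tr}\Gamma^2+2\mu$. Hence $\mathcal I=\mu$.

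Multiplying (19) by $2H$ and integrating yields
$$
\mu''-\mu'-2\mu=2\int_{\mathbb S^2}\big(H_s^2+|\nabla_{\mathbb S}H|^2\big)\ge0 .
$$
For $\eta>0$, the function $\mu-\eta(e^{2s}+e^{-s})$ satisfies the same inequality, so it has no positive maximum. It tends to $-\infty$ as $s\to\pm\infty$, because $\mu$ is bounded. It is therefore nonpositive. Letting $\eta\to0$ gives $\mu=0$. ∎

### 5.3. Proof of Theorem 9

We use the following consequence of (F2):
$$
\text{if }U^{0,r_j}\to0\text{ for some }r_j\to\infty,\text{ then }U=0. \tag{20}
$$
Indeed, $|U|\le C/r_j$ on $Q_{r_j/2}(0)$ for large $j$.

**Step 1. If $U\in\mathcal K$, $U(0)=0$ and $P(t)\ge0$ for all $t$, then $U=0$.**

Choose $r_j\to\infty$ such that $U_j=U^{0,r_j}$ converges. The limit vanishes at time $0$. By (9), $\Phi$ is nondecreasing in $R$. So for each $t<0$, Lemma 8 and (5) give
$$
\Phi_U(0,1,t)\le\Phi_U(0,r_j,t)=\Phi_{U_j}(0,1,t/r_j^2)\to0 .
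$$

**Step 2. If $U\in\mathcal K$ and $U(0)=0$, then $U=0$.**

Let $|x_j|\to\infty$. Since $C_c$ is dense in $L^{3/2,q}$, we have $G_t(\cdot+x_j)\to0$ in $L^1_{\rm loc}$ for each $t$. Every limit of the translates $U(\cdot+x_j,\cdot)$ thus satisfies the assumptions of Step 1, and is zero.

Fix $T>0$. It follows that there is $L$ such that $\mathcal C((x,t),1)\le\varepsilon_0$ whenever $|x|\ge L$ and $-T\le t\le0$. By (F2), $U$ and its spatial derivatives are bounded and continuous in this region. There
$$
|\partial_tb-\xi\Delta b|\le C(|b|+|\nabla b|).
$$
By (F3), $b=0$ on $\{x_3>L\}\times(-T,0]$. On that set $\omega=\operatorname{curl}u$ then satisfies
$$
|\partial_t\omega-\nu\Delta\omega|\le C(|\omega|+|\nabla\omega|),
$$
so $\omega=0$ there too.

Let $t_0\in(-T,0)$ be a Lebesgue point of $t\mapsto\int_{B_{L+1}}|\nabla U|^2$. If $|x_j|\le L$ and $r_j\to0$, then on each bounded cylinder
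$$\int|\nabla U^{(x_j,t_0),r_j}|^2=O(r_j).$$
Every limit of these rescalings is constant in space, hence zero by the Morrey bound. So there is $r>0$ with $\mathcal C((x,t_0),r)\le\varepsilon_0$ for all $|x|\le L$.

Thus $U$ and its spatial derivatives are bounded on a strip $\mathbb R^3\times(t_0-\eta,t_0]$. The second part of (F3) gives first $b=0$ and then $\omega=0$ on this strip. So $u(t_0)$ is harmonic and belongs to $\mathcal M$, which forces $u(t_0)=0$. This holds for a.e. $t_0\in(-T,0)$, and $T$ is arbitrary.

**Step 3. Every $U\in\mathcal K$ has a limit $W=\lim U^{0,r_j}$, with $r_j\to\infty$, that satisfies at time $0$**
$$
v=0,\qquad x\cdot h=0,\qquad P=0. \tag{21}
$$

Work at time $0$ with centre $0$. By (10) and the density of $C_c$, we have $e(R)\le3\int G_0w_R\to0$ as $R\to\infty$. Since $\Phi$ is bounded, (9) forces $\liminf_{R\to\infty}\delta(R)=0$.

Choose $r_j\to\infty$ with $\delta(r_j)+e(r_j)\to0$, and pass to a limit $W\in\mathcal K$. Strong convergence at time $0$ shows that $W(0)$ has $v_\tau=0$, $h_n=0$ and $P=0$.

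Since $v=v_nn$ is divergence-free, $|x|^2v_n$ is independent of $|x|$. As $v\in L^2(B_1)$, this implies $v=0$.

**Step 4. If $U\in\mathcal K$ and $\ell\cdot h(0)=0$ for a constant unit vector $\ell$, then $U=0$.**

Take $W$ from Step 3. At time $0$ it satisfies both (21) and $\ell\cdot h=0$. For every centre $x_0\in\mathbb R\ell$ we then have $(x-x_0)\cdot h=0$, and so $\delta=e=0$. By (9), $\Phi_W(x_0,R,0)$ is independent of $R$.

For a locally integrable function $f$, one has $r^{-1}\int_{B_r(x_0)}|f|\to0$ as $r\to0$ for $\mathcal H^1$-a.e. $x_0$ [EG, §2.4.3]. Choose such a point on $\mathbb R\ell$ for $f=|W(0)|^2$. Dyadic summation and the Morrey bound give $\Phi_W(x_0,R,0)\to0$ as $R\to0$. Hence $W(0)=0$. Step 2 gives $W=0$, and (20) gives $U=0$.

**Step 5. Conclusion.**

Let $U\in\mathcal K$, and take $W$ from Step 3. We claim that there is $\rho>0$ such that
$$\mathcal C_W((x,0),\rho|x|)\le\varepsilon_0\qquad\text{for all }x\ne0.$$
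Otherwise there are $\rho_j\to0$ and $x_j\ne0$ such that $W_j=W^{(x_j,0),\rho_j|x_j|}$ has $\mathcal C_{W_j}(0,1)>\varepsilon_0$. By (21),
$$
\big(x_j/|x_j|+\rho_jx\big)\cdot h_j(x,0)=0 .
$$
A subsequence converges to a nonzero element of $\mathcal K$ with $\ell\cdot h(0)=0$, where $\ell=\lim x_j/|x_j|$. This contradicts Step 4.

By the claim and (F2), $W(0)$ is smooth away from the origin and bounded by $C/|x|$. By (6) and (21), its component $h$ satisfies the assumptions of Lemma 10. So $W(0)=0$. Step 2 and (20) give $U=0$. ∎

## 6. Proof of Theorems 1 and 3

Let $U$ be a strong solution on $[0,T_*)$, as in Section 4, satisfying one of the hypotheses. We show that it extends beyond $T_*$.

Proposition 6 bounds $\|U(t)\|_{\mathcal M}$. Integrating (12) over a time interval of length $R^2$ then bounds $R^{-1}\int_{Q_R}|\nabla U|^2$. So $U(\cdot,T_*+\cdot)$ is $A$-bounded for some $A$.

We claim that for some small $r>0$,
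$$
\mathcal C((x,T_*),r)\le\varepsilon_0\qquad\text{for all }x\in\mathbb R^3. \tag{22}
$$
Otherwise Lemma 8 gives $x_j$ and $r_j\to0$ such that $U_j=U^{(x_j,T_*),r_j}$ converges to an $A$-bounded solution $W$ on $(-\infty,0)$ with $\mathcal C_W(0,1)\ge\varepsilon_0$.

In every case except (c3), $P_-$ is bounded in $L^\infty_tL^{3/2,q}$, and we may enlarge $q$ so that $1<q<\infty$. By scale invariance and weak compactness, $W$ satisfies (18) for $t<0$. By continuity in time it also does so at $t=0$.

In case (c3) we have $\sigma<\infty$. So for each $\tau>0$,
$$
\|(P_j)_-\|_{L^\sigma(-\tau,0;L^s)}=\|\mathcal B_+\|_{L^\sigma(T_*-\tau r_j^2,\,T_*;L^s)}\to0 .
$$
Hence $P_W(t)\ge0$ for a.e. $t$, and by continuity for all $t\le0$.

In all cases $W\in\mathcal K$, so $W=0$ by Theorem 9. This contradiction proves (22). By (F2), $U$ is bounded up to time $T_*$, and by (F1) it extends.

Theorem 3 follows by taking $b=0$ in (c1)–(c3) and using weak–strong uniqueness.

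For Theorem 1, let $U$ be a suitable weak solution. The function $|U|^3+|\Pi|^{3/2}$ is integrable over $\mathbb R^3$ and finite time intervals. Hence (3) implies the global energy inequality starting from a.e. time $t_1$. Also $U(t_1)\in H^1$ for a.e. $t_1$. For such $t_1\in(0,T_0)$, (F1) shows that $U$ coincides with the strong solution starting at $t_1$. Applying the result above from a slightly later time, we see that this strong solution exists beyond $T_0$. Since $t_1$ can be arbitrarily small, there are no singular points in $\mathbb R^3\times(0,T_0]$. ∎
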